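\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Disc}{\mathbb{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\RG}{\mathcal{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Marg}{\mathfrak{M}}
\newcommand{\half}{\frac{1}{2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
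\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title[K3 theories from convergent perturbation theory]{K3 superconformal field theories from convergent perturbation theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that conformal perturbation theory converges for the supersymmetric marginal deformations of unitary $N=(4,4)$ theories with central charge $6$ which have no free fermions and satisfy a bound of Onsager type. The radius of convergence does not depend on the number or on the positions of the fields. The deformed correlation functions satisfy the Ward identities of two copies of the minimal $W$-algebra $W_{-2}(\mathfrak{psl}(2|2),f)$. For real couplings they are reflection positive, and the generator of dilations has discrete spectrum with finite multiplicities. Starting from a lattice model, we obtain the $80$-parameter family predicted by the theory of K3 sigma models, in a neighbourhood of that model. Almost every member of the family has an irrational scaling dimension.
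\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An interacting quantum field theory is usually presented as a perturbation of a theory that can be solved. The basic problem of constructive field theory is to turn such a presentation into a Hilbert space with local fields. In two-dimensional conformal field theory (CFT) the supply of solvable models is very large, since they can be assembled from the representations of their chiral symmetries. These symmetries are described either by unitary vertex operator superalgebras (VOSAs) or by conformal nets on the circle. The two descriptions were related in \cite{CKLW}. It is now known that every local conformal net comes from a unitary vertex operator algebra \cite{HT25,HT26}, and the converse has been established in the strongly rational case \cite{OAI}.

Far less is known without rationality. Carpi and Gaudio \cite{CG} constructed the nets of all unitary minimal $W$-algebras. These include the $N=4$ super-Virasoro nets, which they proved not to be completely rational. The constructions that build a two-dimensional theory out of finitely many chiral sectors are therefore not available for them. Yet the $N=4$ algebra with central charge $6$ owes its importance to two-dimensional theories. It is the chiral symmetry expected of sigma models whose target is a K3 surface, and these should form a moduli space of dimension $80$ \cite{Sei,AM,NW}. Only special points and subfamilies, such as Gepner models and orbifolds of tori, have been constructed.

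The remaining theories are defined in physics by \emph{conformal perturbation theory}: one inserts the formal expression $\exp\int\varphi(z)\,\dd^2z$, where $\varphi$ has weights $(1,1)$, in the correlation functions of a known model. The terms of this series need renormalization. The convergence of the renormalized series is taken for granted in the conjectural picture of moduli spaces of CFTs, see e.g.\ \cite{KS}. As far as we know, marginal deformations had been constructed only in the current-current case, where the answer is explicit \cite{Mor}; see also \cite{BFM} for the Thirring model. Liouville theory is an interacting non-rational CFT obtained by probabilistic methods \cite{GKRV,BGKRX}, but it has continuous spectrum and no vacuum vector.

In this article we prove the convergence of conformal perturbation theory for $N=(4,4)$ theories of K3 type (Theorem \ref{theo:main}). The only analytic hypothesis is a bound on the correlation functions of the unperturbed theory, which we call tameness. The sum of the series is again superconformal. For real couplings it is unitary and has discrete spectrum. We verify tameness for the model of Gaberdiel, Taormina, Volpato and Wendland \cite{GTVW} and so obtain a real analytic family of theories along all its $80$ marginal directions. In almost every member, all weight-one currents of the model other than the R-symmetry currents cease to be conserved, and some scaling dimension is irrational (Theorem \ref{theo:K3}). To our knowledge, these are the first unitary CFTs constructed by marginal deformations that are not of current-current type. The result is local in the couplings. We do not prove modular invariance, and we do not identify the theories with functional integrals over maps to a K3 surface.

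The proof combines two known ideas. The first is the variational formula for the derivative of a correlation function with respect to a coupling \cite{RSZ,HH}, together with the observation, familiar in physics, that the supersymmetry variation of the perturbing field is a total derivative. The second is the renormalization group for polymer activities of Brydges and Yau \cite{BY,Bry}; see \cite{GMR} for a related analytic construction of a fermionic fixed point. Here the operator product expansion of the unperturbed theory replaces Gaussian integration. We lift the variational formula to a differential equation for fixed points of the renormalization group. Supersymmetry shows that it can be solved to all orders, and its right-hand side is bounded in a Banach space, which gives convergence. Unitarity follows by realizing the fixed point as the scaling limit of a reflection positive lattice gas. Discreteness of the spectrum follows from an estimate at very small complex couplings and the three circles theorem.

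Section \ref{sec:prelim} describes the unperturbed theories and the lattice example. Section \ref{sec:RG} contains the renormalization group and does not use supersymmetry. In Section \ref{sec:deform} we state and prove the main theorem and apply it to the example.

\section{Preliminaries}\label{sec:prelim}

Let $\W=W_{-2}(\mathfrak{psl}(2|2),f)$ be the $N=4$ super-Virasoro VOSA with central charge $6$, see \cite[Section 8.4]{KW} and \cite[Section 4.5]{CG}. It is generated by the conformal vector $T$, by three vectors $J^\pm,J^3$ of weight $1$ generating affine $\mathfrak{sl}_2$ at level one, and by two doublets $G^{\pm A}$, $A=1,2$, of odd vectors of weight $\frac32$. A \emph{current} is a homogeneous linear combination $X$ of these generators, and $h_X$ is its weight. For $k\geq0$, the product $X_{(k)}X'$ of two currents is a linear combination of the vacuum, of currents and of their derivatives. With $\epsilon^{AB}$ antisymmetric, we normalize the generators so that
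\begin{equation}\label{eq:GG}
[G^{+A}_r,G^{-B}_{r'}]=\epsilon^{AB}\bigl(2L_{r+r'}+2(r-r')J^3_{r+r'}\bigr),\qquad r,r'=\pm\tfrac12 .
\end{equation}

We consider unitary full vertex operator superalgebras $F$ whose left and right conformal vectors belong to two commuting copies of $\W$. See \cite{HK,Mor,AMT} for full vertex algebras. Thus $F=\bigoplus F_{h,\bar h}$ is a unitary module of the two copies, with vertex operators $Y(a,x)$, $x\in\C^\times$. Modes of right currents carry a bar. We put $D_0=L_0+\bar L_0$ and $s=L_0-\bar L_0$, and we write $F_\Delta$ for the eigenspaces of $D_0$. Vectors $a\in F_\Delta$ have \emph{weight} $\Delta_a=\Delta$. The parity is $2s$ modulo $2$, and $F_0=\C\Omega$. Signs due to the exchange of odd objects are always understood.

We use the correlation functions $\la a_1(x_1)\cdots a_n(x_n)\ra_F$ on the plane and $\la a_1(x_1)\cdots a_n(x_n)\ra_\T$ on the square tori $\T=\C/\ell\Z[i]$. The latter are traces over $F$, and odd fields are antiperiodic in them. The following usual properties are part of what we mean by a \emph{theory}.

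\begin{itemize}
\item[(F1)] The correlation functions are smooth at distinct points, graded symmetric and translation invariant. They do not change if $\Omega$ is inserted, or if every $a(x)$ is replaced by $(\lambda^{D_0}a)(\lambda x)$ and $\ell$ by $\lambda\ell$, where $\lambda>0$. On the plane they are M\"obius covariant and satisfy the Ward identities of the currents, see (C1)--(C3) in Section \ref{sec:deform}.
\item[(F2)] A product $o$ of fields in a disc $\Disc(x,R)$ creates the vector
\[
o^x=Y(a_1,x_1-x)\cdots Y(a_n,x_n-x)\Omega\in\textstyle\prod_\Delta F_\Delta .
\]
If all other fields lie outside the closed disc, $o$ can be replaced by $\sum_\Delta o^x_\Delta(x)$.
\item[(F3)] There is an antiunitary involution $\Theta$ preserving the $F_{h,\bar h}$ and the currents. Let it act on products by reversing the order and sending $a(x)$ to $(\Theta a)(\bar x)$. Then $\Theta$ conjugates the correlation functions. Moreover $\la1\ra_\T>0$, and $\la\Theta o\cdot o\ra_\T\geq0$ for every linear combination $o$ of products of fields in $0<\operatorname{Im}x<\ell/2$.
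\end{itemize}

\begin{defin}
A theory is of \emph{K3 type} if $F_{\half,0}=F_{0,\half}=0$. It is \emph{tame} if there is $\kappa>1$ such that $\dim F_{\leq\Delta}\leq\kappa^\Delta$ for all $\Delta\geq0$ and
\begin{align}
\bigl\|R_2^{-D_0}Y(a_1,x_1)\cdots Y(a_n,x_n)R_1^{D_0}\bigr\|&\leq\prod_i(\kappa/r_i)^{\Delta_i}\|a_i\|,\label{eq:tame}\\
\bigl|\la a_1(x_1)\cdots a_n(x_n)\ra_\T\bigr|&\leq\kappa\prod_i(\kappa/r_i)^{\Delta_i}\|a_i\|\label{eq:tametorus}
\end{align}
for all $a_i\in F_{\Delta_i}$ and all disjoint discs $\Disc(x_i,r_i)$. In \eqref{eq:tame} the discs lie in the annulus $R_1<|z|<R_2$, and in \eqref{eq:tametorus} we require $r_i\leq\ell/4$.
\end{defin}

Let $F$ be of K3 type. Consider the span of the vectors $G_{-\half}\bar G_{-\half}\chi$, where $G,\bar G$ are odd currents and $\chi\in F_{\half,\half}$ belongs to a doublet for both copies of $\mathfrak{sl}_2$. We write $\Marg$ for the real space of its $\Theta$-fixed vectors. These are the supersymmetric \emph{marginal fields}. Their properties are well known, but we need them without any use of positivity.

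\begin{lem}\label{lem:BPS}
Let $A$ be a commutative $\C$-algebra. Suppose that the modes $X_{(k)}$, $k\geq0$, of the left and right currents act $A$-linearly on $F_{\leq6}\otimes A$ with values in $F\otimes A$, that they shift $(h,\bar h)$ as usual and satisfy the usual commutation relations on $F_{\leq5}\otimes A$, and that the zero modes of the weight-one currents act as in $F$. Let $\varphi$ be a linear combination of vectors $G_{-\half}\bar G_{-\half}\chi$ formed with these modes. Then $L_0\varphi=\bar L_0\varphi=\varphi$. For every left current $X$, the vector $\psi=X_{(1)}\varphi$ is quasi-primary with $L_0\psi=(h_X-1)\psi$ and $\bar L_0\psi=\psi$, it vanishes if $h_X=1$, and
\begin{equation}\label{eq:total}
X_{(0)}\varphi=L_{-1}X_{(1)}\varphi,\qquad X_{(k)}\varphi=0\quad(k\geq2).
\end{equation}
The analogue of \eqref{eq:total} for right currents holds for both $\varphi$ and $\psi$. The same is true with left and right exchanged.
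\end{lem}

\begin{proof}
At level one, a left triplet in $F_{1,\half}$ would lie in $J_{-1}F_{0,\half}=0$. Let $\chi^+$ be the upper component of a left doublet. Then $G^{+A}_{-\half}\chi^+=0$, and all vectors $G_{-\half}\chi$ are combinations of the singlets $\xi^B=G^{-B}_{-\half}\chi^+$. Since $F_{0,\half}=0$, the modes that lower $h$ kill $\chi^+$, and those that lower it by at least $1$ kill $\xi^B$. Now \eqref{eq:GG} gives
\[
L_0\chi^+=\tfrac12\chi^+,\qquad G^{+A}_{\half}\xi^B=2\epsilon^{AB}\chi^+,\qquad G^{+A}_{-\half}\xi^B=2\epsilon^{AB}L_{-1}\chi^+ .
\]
By $\mathfrak{sl}_2$-covariance, $\xi^B$ satisfies \eqref{eq:total}. The same argument applies on the right, and left and right modes supercommute.
\end{proof}

\begin{ex}\label{ex:GTVW}
Let $\Xi$ be the odd unimodular lattice of signature $(6,6)$ formed by the vectors $(p,\bar p)/\sqrt2$ with $p,\bar p\in\Z^6$, $\sum p_j$ even, and $\bar p-p$ congruent to $(0,\dots,0)$ or $(1,\dots,1)$ modulo $2$. Let $F_\Xi$ be its lattice theory. It contains six copies of level-one affine $\mathfrak{sl}_2$ on each side, and $(F_\Xi)_{\frac32,0}=(\C^2)^{\otimes6}$. By \cite{GTVW}, see also \cite{HM}, this space contains four vectors which generate a unitary copy of $\W$ together with the first $\mathfrak{sl}_2$ and the conformal vector. The same holds on the right. Properties (F1)--(F3) are standard for lattice theories, and $F_\Xi$ is of K3 type. For each $j=2,\dots,6$, the sector with spin $\half$ in positions $1$ and $j$ on both sides contains four bidoublets $\chi$. By the formulas in the proof of Lemma \ref{lem:BPS}, each of them gives four independent marginal fields. Hence $\dim\Marg=80$.
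\end{ex}

\begin{prop}\label{prop:tame}
The theory $F_\Xi$ is tame.
\end{prop}

\begin{proof}
We use Onsager's electrostatic argument \cite{Ons}. Give $\Xi\otimes\R=\R^{12}$ its Euclidean product. Let $\sigma$ be a smooth $\R^{12}$-valued charge on the circle $|z-x|=r$, with total charge $\lambda\in\Xi$ and moments $u_m=(u_m^L,u_m^R)=\int(z-x)^m\dd\sigma$, $m\geq1$. Define the coherent vector and the interaction energy by
\[
\xi_\sigma=\exp\Bigl(\sum_{m\geq1}\frac{u^L_m\cdot\alpha_{-m}+\overline{u^R_m}\cdot\bar\alpha_{-m}}{m}\Bigr)e^\lambda,\qquad
I(\sigma,\sigma')=-\iint\log|z-w|\,\dd\sigma(z)\cdot\dd\sigma'(w).
\]
With $\zeta_m=u_m/(\sqrt m\,r^m)$ we have $\|r^{-D_0}\xi_\sigma\|^2=e^{I(\sigma,\sigma)}=r^{-|\lambda|^2}e^{\sum|\zeta_m|^2}$.

A planar correlation function of coherent vectors in disjoint discs vanishes unless the total charge is zero, and then it has modulus $\exp(-\sum_{i<j}I(\sigma_i,\sigma_j))$. Since $I$ is positive on neutral charges, this is at most $\prod_ie^{I(\sigma_i,\sigma_i)/2}$. One disc may be centred at infinity. So for $a_i=\xi_{\sigma_i}$ this product bounds the matrix elements of the operator in \eqref{eq:tame} between coherent unit vectors. On each charge sector that operator is a multiple of $(R_1/R_2)^{D_0}$, composed with a shift of charge and with Weyl unitaries on both sides. Hence its norm is attained on coherent vectors.

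The normalized Fock monomials are obtained from the Taylor coefficients of $\xi_\sigma$ in the $\zeta_m$. By Cauchy's estimate, a monomial of weight $\Delta$ in the $i$-th disc contributes a factor at most $(\sqrt e/r_i)^\Delta$. As $\dim F_{\leq\Delta}$ grows subexponentially, \eqref{eq:tame} follows.

On the torus we may take $\ell=1$. Complete the square in the theta function formula for the correlation functions, cf.\ \cite{MT}. Their modulus is then bounded by a constant times
\[
\sum_{\mu\in\Xi}e^{-\pi|\mu+p|^2}\exp\Bigl(-\sum_{i<j}I_\T(\sigma_i,\sigma_j)\Bigr),\qquad p=\sum_i\int\operatorname{Im}z\,\dd\sigma_i ,
\]
where $I_\T$ is defined by the Green function of the torus. The sum over $\mu$ is bounded in $p$, and $I_\T$ is positive on neutral charges. For $r\leq\frac14$ we have $|I_\T(\sigma,\sigma)-I(\sigma,\sigma)|\leq C(|\lambda|^2+\sum|\zeta_m|^2)$. Cauchy's estimate now gives \eqref{eq:tametorus}.
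\end{proof}

\section{The renormalization group}\label{sec:RG}

Let $F$ be a tame theory. Fix $\Lambda>8$ such that neither $\Lambda$ nor $\Lambda-1$ is a weight, and put $V=F_{<\Lambda}$. Fix $\delta\in(0,\frac1{10})$ such that the numbers $\Lambda-1$, $\Lambda$ and the weights below $\Lambda+1$ are more than $5\delta$ apart. We write $e^{x\cdot\partial}$ for $\exp(xL_{-1}+\bar x\bar L_{-1})$ followed by the projection onto $V$. We shall choose, in this order, a large odd integer $L\geq101$, a large number $\Gamma$ and a small number $\delta_0\leq\delta$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Polymers}

A \emph{monomial} in a set $U$ is a finite family of disjoint open discs $\Disc(x_i,r_i)\subset U$, with rational centres and radii, labelled by vectors $a_i\in F_{\Delta_i}$. For fixed discs and weights we use the projective tensor norm multiplied by $\prod(\kappa/r_i)^{\Delta_i}$. The $\ell^1$-sum over all discs and weights is the separable Banach space of \emph{observables} in $U$. Observables in disjoint sets can be multiplied, and the norm is submultiplicative. Rescaling as in (F1) is an isometry. An observable is evaluated by putting the field $a_i$ at $x_i$. By \eqref{eq:tame},
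\begin{equation}\label{eq:state}
\|R^{-D_0}o^x\|\leq\|o\|\qquad\text{for every observable $o$ in }\Disc(x,R).
\end{equation}

A \emph{block} $B$ is a closed unit square with centre $x_B\in\Z[i]$, and $B_0$ is the block centred at $0$. When we speak of the block of a point, we use half-open squares. A \emph{polymer} $P$ is a connected finite union of blocks, and $|P|$ is their number. Let $P^+$ be the open $\half$-neighbourhood of $P$, and let $\Ob(P)$ be the space of observables in $P^+$ with radii at most $\half$. Disjoint polymers have disjoint neighbourhoods. We write $a[B]$ for the vector $a$ in the disc $\Disc(x_B,\half)$.

An \emph{activity} $K$ assigns an even element $K(P)\in\Ob(P)$ to every polymer. On a torus of integer side, its partition function is
\[
\mathcal Z(K)=\sum_{\{P_1,\dots,P_m\}\text{ disjoint}}\la K(P_1)\cdots K(P_m)\ra_\T .
\]
A \emph{marking} $g$ of $K$ is a decomposition $K(P)=\sum_{B\subset P}g_B(P)$. Its norm is
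\[
\|g\|=\sup_B\sum_{P\supset B}\gamma(P)\|g_B(P)\|,\qquad\gamma(P)=\Gamma^{\max(|P|,4)} .
\]

The \emph{$L$-blocks} are the squares of side $L$ centred in $L\Z[i]$, and $\overline P$ is the smallest union of $L$-blocks containing $P$. A polymer is \emph{small} if $|P|<16$ and \emph{large} otherwise. Let $B^*$ be the square of side $31$ concentric with $B$. It contains all small polymers through $B$, and $\overline{B^*}$ has at most four $L$-blocks.

We now define the renormalization map. Each term $o=g_B(P)$ is split into \emph{pieces}. A piece is a triple formed by an observable, a polymer, and a union of $L$-blocks called its support. If $P$ is large, there is the single piece $(o,P,\overline P)$. If $P$ is small, let $a\in V$ be the component of $o^{x_B}$ of weight less than $\Lambda$. The pieces are then
\begin{equation}\label{eq:pieces}
(o,P,\overline{B^*}),\qquad(-a[B],B,\overline{B^*}),\qquad(a[B],B,\overline B).
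\end{equation}
This way of moving the low weight part to a single block is adapted from \cite{Bry}. For a connected union $W$ of $L$-blocks, we sum the products of the observables over all families of pieces whose polymers are disjoint and whose supports have union $W$. We make one change in the terms with a single piece. There the first two pieces in \eqref{eq:pieces} add up to $o-a[B]$, and we replace this by the vector $o^{x_B}-a$ in the disc $\Disc(x_B,L/2)$. Finally we rescale by $L^{-1}$. The resulting activity is $\RG(g)$. The same definition works on large tori whose side is a multiple of $L$.

Let $E$ be the Banach space of families $u(P)\in\Ob(P)$, $P\supset B_0$, with norm $\sum_P\gamma(P)\|u(P)\|$. Its elements are \emph{insertions}, and they can be placed at any block by translation. Define
\[
\pi:E\to V,\qquad\pi u=\sum_P\bigl(u(P)^0\bigr)_{<\Lambda}.
\]
An even $g\in E$, placed at all blocks, is a marking of a translation invariant activity, which we call $\Sigma g$. Let $\eta$ be a parameter of square zero with the parity of $u$. Place $u$ at a block of centre $d$ in the central $L$-block, and let $S_du\in E$ be the coefficient of $\eta$ in $\RG(g+\eta u)$. For $g=0$ we write $S_d^0$. Note that
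\begin{equation}\label{eq:dR}
\frac{\dd}{\dd\tau}\RG(g+\tau g')\Big|_{\tau=0}=\Sigma\Bigl(\sum_dS_dg'\Bigr)\qquad(g,g'\in E\text{ even}).
\end{equation}

\begin{lem}\label{lem:RG}
If $L$ and then $\Gamma$ are large enough, the following hold.
\begin{itemize}
\item[(i)] The part $\RG_m$ of degree $m$ of $\RG$ satisfies
\[
\sup_B\sum_{W\supset B}2^{|W|}\gamma(W)\|\RG_m(g)(W)\|\leq(C\|g\|)^m,
\]
and so does its multilinear form. In particular $\|S_d-S^0_d\|\leq C\|g\|$ for small $g$.
\item[(ii)] On a torus, $\mathcal Z(\RG(g))=\mathcal Z(K)$ for every marking $g$ of $K$.
\item[(iii)] $\pi S_d^0=L^{-D_0}e^{d\cdot\partial}\pi$, and $S^0_d$ has norm at most $\half L^{-\Lambda}$ on $\ker\pi$.
\end{itemize}
\end{lem}

\begin{proof}
(i) The blocks of $P$ can be visited by a walk of at most $2|P|$ steps, and $L$ consecutive blocks of the walk lie in at most four $L$-blocks. Hence, for large $P$,
\begin{equation}\label{eq:large}
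|\overline P|\leq4+8|P|/L\leq|P|/2,\qquad\gamma(\overline P)\leq\Gamma^{-|P|/2}\gamma(P).
\end{equation}
For polymers of size $n$, only $O((n+L)^2)$ marks can give a piece whose support contains a given $L$-block. So the sum of $6^{|W|}\gamma(W)\|o\|$ over the pieces $(o,P,W)$ with this property is at most $C\|g\|$. The weight $\gamma$ is submultiplicative under unions. The claim follows from the usual bound of a sum over connected families by a sum over trees \cite{KP,Bry}.

(ii) The observables of the pieces with polymer $P$ add up to $K(P)$. So $\mathcal Z(K)$ is a sum over families of pieces with disjoint polymers. Group each family by the connected components of the union of its supports. Polymers in different components are automatically disjoint, so the sum factorizes over components. The change in the single-piece terms does not affect the evaluation, by (F2), since the other components stay outside $\Disc(x_B,L/2)$.

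(iii) The first identity holds by construction. If $P\supset B$ is small, then $P^+\subset\Disc(x_B,24)$. By \eqref{eq:state}, the vector $o^{x_B}-a$ in its new disc has norm at most
\[
\sum_{\Delta>\Lambda}(48\kappa/L)^\Delta\|o\|\leq CL^{-\Lambda-5\delta}\|o\|\leq\tfrac14L^{-\Lambda}\|o\|,
\]
and $\gamma(\overline{B^*})\leq\gamma(P)$. Large polymers contribute at most $\Gamma^{-8}\|u\|$. If $\pi u=0$, the sum of the vectors $a$ of the small polymers is minus the corresponding sum over the large ones. By \eqref{eq:state} it contributes at most $C(L)\Gamma^4\sup_{n\geq16}n^\Lambda\Gamma^{-n}\|u\|$. Both bounds are as small as we wish for large $\Gamma$.
\end{proof}

\subsection{Backgrounds and their correlation functions}

We allow coefficients in an algebra $A$, which is $\C$, or $A_n=\C[t_1,\dots,t_q]/\m^n$ with $\m=(t_1,\dots,t_q)$, or the algebra $A_\infty$ of power series of finite norm. The norm of $\sum c_\alpha t^\alpha$ is $\sum\|c_\alpha\|\rho^{|\alpha|}$, for a parameter $\rho>0$. Bounded multilinear maps extend to these coefficients with the same bounds. Hence \emph{all constants below are independent of $A$ and $\rho$}. We omit the factor $\otimes A$ from the notation, and weights always refer to $D_0$.

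For $x\in\C$, let $S_x=S_d$, where $d$ is the position of the block of $x$ inside its $L$-block. Put $S_x^k=S_{x/L^{k-1}}\cdots S_{x/L}S_x$. We look for insertions $\iota(a,x)$ which represent the field $a$ at the point $x$ when they are placed at the block of $x$. They should satisfy
\begin{equation}\label{eq:refine}
S_x\,\iota(a,x)=\iota(L^{-D}a,x/L).
\end{equation}
For $g=0$ and $D=D_0$, there is a unique bounded $\Z[i]$-periodic solution $\iota^0$ with $\pi\iota^0(a,x)=e^{x\cdot\partial}a$ on the block $B_0$. Indeed, by Lemma \ref{lem:RG}(iii), the equation for the $\ker\pi$-valued difference $\iota^0(a,x)-(e^{x\cdot\partial}a)[B_0]$ is a contraction. This solution lives on polymers of at most four blocks.

\begin{defin}
A \emph{background} over $A$ is a triple $y=(g,\iota,D)$ within distance $\delta_0$ of $y^0=(0,\iota^0,D_0)$, which satisfies $\RG(g)=\Sigma g$ and \eqref{eq:refine}. Here $g\in E$ is even, $x\mapsto\iota(\cdot,x)$ is a $\Z[i]$-periodic Borel function with values in the even linear maps $V\to E$, with the supremum norm, and $D\in\operatorname{End}V$ commutes with $D_0$ and $s$ and kills $\Omega$.
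\end{defin}

Fix a background and put $K=\Sigma g$.

\begin{lem}\label{lem:Pi}
There are uniformly bounded maps $\Pi_x:E\to V$ such that $\Pi_x\iota(a,x)=a$, $\Pi_{x/L}S_x=L^{-D}\Pi_x$ and
\[
\|S_x^ku-\iota(L^{-kD}\Pi_xu,x/L^k)\|\leq CL^{-k\Lambda}\|u\| .
\]
\end{lem}

\begin{proof}
For small $\delta_0$ we have $E=\iota(V,x)\oplus\ker\pi$, uniformly in $x$. In this splitting $S_x$ is triangular. Its diagonal blocks are $L^{-D}$ and a map $p_x$ of norm at most $L^{-\Lambda}$. Let $b_x:\ker\pi\to V$ be the remaining block. On $\ker\pi$ put
\[
\Pi_x=\sum_{k\geq0}L^{(k+1)D}\,b_{x/L^k}\,p_{x/L^{k-1}}\cdots p_x .
\]
The series converges geometrically because $\|L^{kD}\|\leq L^{k(\Lambda-4\delta)}$. The resulting map intertwines $S_x$ with $L^{-D}$. Its kernel is a graph over $\ker\pi$ on which $S_x$ acts through $p_x$, and this gives the estimate.
\end{proof}

Let $\omega(u)$ be the $\Omega$-component of $\Pi_0u$. Then
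\begin{equation}\label{eq:top}
S_0^ku=\omega(u)\,\iota(\Omega,0)+O(L^{-k\delta}\|u\|).
\end{equation}
A \emph{multiple insertion} with marks $B_1,\dots,B_n$ is a family $\bu=(u_I)$, indexed by the non-empty sets $I\subset\{1,\dots,n\}$, where $u_I$ is an insertion placed at $B_{\min I}$. We call the terms with $|I|\geq2$ \emph{merged}. We regard $\bu$ as the perturbation $g+\sum_I\eta^Iu_I$, with parameters $\eta_i$ of square zero and of the appropriate parity. Then $\RG$ maps $\bu$ to a multiple insertion whose marks are the rescaled $\overline{B_i}$. After finitely many steps all marks are $B_0$. From then on, any two of the $u_I$ have overlapping polymers, and $u_{\{1,\dots,n\}}$ evolves by $S_0$. We define $\omega(\bu)$ as the value of $\omega$ on this last insertion.

The next lemma identifies $\omega(\bu)$ with an expectation value. Let $\T_j$ be the torus of side $2L^j$. A polymer of $\T_j$ is \emph{short} if it lifts to a planar polymer of diameter at most $L^j-1$, and \emph{long} otherwise. A \emph{completion} of $(g,\bu)$ is a marking and a multiple insertion on $\T_j$ which agree with $g$ and $\bu$ on short polymers. We require the long part of the marking to have norm at most $\delta_0$. The \emph{expectation} of a completion is the coefficient of $\eta_1\cdots\eta_n$ in the partition function, divided by the constant coefficient.

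\begin{lem}\label{lem:torus}
There is $c_0=1+O(\delta_0)$ in $A$ such that the expectations of the completions of $(g,\bu)$ tend to $c_0\,\omega(\bu)$ as $j\to\infty$, uniformly over completions of bounded norm.
\end{lem}

\begin{proof}
The value of $\RG$ on $W$ depends only on polymers within distance $24$ of $W$ before rescaling. So $\RG$ maps completions to completions, if we mark the short polymers by $g$ and the long ones uniformly. The required bound holds because a long polymer of $\T_j$ has at least $L^j/2$ blocks. Indeed, by Lemma \ref{lem:RG}(i) there is $j_0$, independent of $\delta_0$, such that on $\T_j$, $j\geq j_0$, the long part of the new marking, or of a new single insertion, is at most $\half L^{-\Lambda}$ times the norm of the old one. We iterate until we reach $\T_{j_0}$. There the partition function is $\la1\ra_\T+O(\delta_0)$ by \eqref{eq:tametorus}, so it is invertible.

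A fixed number of steps reduces the claim to a single insertion $u$ at $B_0$. If $\omega(u)=0$, then \eqref{eq:top} and the bound on the long parts show that the insertion reaching $\T_{j_0}$ tends to zero, and so does the expectation. Now let $\mathbf 1(W)$ be the sum of $\prod K(P_i)$ over the disjoint families of polymers meeting $B_0$ with $B_0\cup\bigcup P_i=W$. The same formula on $\T_j$ gives a completion with expectation exactly $1$. Since $\omega(\mathbf 1)=1+O(\delta_0)$, we can take $c_0=\omega(\mathbf 1)^{-1}$.
\end{proof}

In particular, $\omega(\bu)$ depends only on the underlying sum over disjoint polymers. A product of two insertions whose marks meet contributes zero to it.

Let $x_1,\dots,x_n$ be distinct and $a_i\in V$. Start from the insertions $\iota(L^{kD}a_i,L^kx_i)$ without merged terms, and apply $k$ steps. At each stage $u_I$ lives on polymers passing within distance $1$ of all its marks. By the factor $2^{|W|}$ in Lemma \ref{lem:RG}(i), a merged term is therefore $O(C^l2^{-cL^l})$ when $l$ steps remain. Quantities of this size will be called \emph{negligible}. They remain so after $O(l)$ further steps. Consequently the result converges, as $k\to\infty$, to a multiple insertion $(\iota_I)$, with $\iota_{\{i\}}=\iota(a_i,x_i)$. If the points are at least $1/L$ apart, then
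\begin{equation}\label{eq:merged}
\|\iota_I\|\leq C_n2^{-\operatorname{diam}\{x_i:\,i\in I\}/2}\prod_{i\in I}\|a_i\| .
\end{equation}
The \emph{correlation functions} of the background are
\[
\la a_1(x_1)\cdots a_n(x_n)\ra=\omega\bigl((\iota_I)\bigr).
\]
If $\bb$ is a product of fields $b_j(y_j)$, we write $\lambda\cdot\bb$ for the product of the $(\lambda^Db_j)(\lambda y_j)$. By construction $\la L\cdot\bb\ra=\la\bb\ra$. Given $u\in E$, we let $\la u;\bb\ra_{k,x}$ be the value of $\omega$ on the multiple insertion formed by $u$, placed at the block of $L^kx$, and by the $\iota_I$ of $L^k\cdot\bb$.

\begin{prop}\label{prop:corr}
The correlation functions are graded symmetric, and those of $y^0$ are the correlation functions of $F$. Locally uniformly in distinct points,
\begin{equation}\label{eq:star}
\la u;\bb\ra_{k,x}=\bigl\la(L^{-kD}\Pi_{L^kx}u)(x)\,\bb\bigr\ra+O(L^{-k\Lambda}\|u\|).
\end{equation}
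If $|x_i|\leq R$ and $|x_i-x_j|\geq r$ for $i\neq j$, then
\begin{equation}\label{eq:growth}
|\la a_1(x_1)\cdots a_n(x_n)\ra|\leq\bigl(n(2+R)(2+r^{-1})\bigr)^{Cn}\prod_i\|a_i\| .
\end{equation}
\end{prop}

\begin{proof}
Symmetry follows from Lemma \ref{lem:torus}. For $g=0$, the map $\RG$ preserves the planar evaluation of a multiple insertion, and $\omega$ is this evaluation. After rescaling by $L^{-k}$, the insertion $\iota^0(L^{kD_0}a,L^kx)$ creates at $x$ the vector $a$ plus components of weight $\Delta>\Lambda$ and size $O(C^\Delta L^{k(\Delta_a-\Delta)})$. By tameness they do not contribute in the limit.

For \eqref{eq:star}, split $u$ into $\iota(\Pi_{L^kx}u,L^kx)$ and a remainder. The first part gives the main term up to negligible ones. When $l$ steps remain, the remainder has norm at most $CL^{-(k-l)\Lambda}\|u\|$ by Lemma \ref{lem:Pi}. The terms in which it merges with $\bb$ at that step contribute $O(C^l2^{-cL^l})$ times this norm. Summing over $l$ gives the error term.

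For \eqref{eq:growth}, take $\|a_i\|=1$ and give each $\eta_i$ the norm $n^{-1}C^{-k}$. The perturbation then stays in the ball of convergence of $\RG$ for $k$ steps, so the coefficient of $\eta_1\cdots\eta_n$ is at most $(nC^k)^n$. We need $k_0=O(\log((2+R)(2+r^{-1})))$ steps to pass from scale $\min(r,1)$ to a single block. Starting $l+1$ rather than $l$ steps earlier changes the result by at most $(nC^{k_0+l})^n2^{-cL^l}$. The sum over $l$ has the required form.
\end{proof}

By unitarity of $F$, a vector $a\in V$ is determined by the functions $\la a(0)b(y)\ra_F$ with $b\in V$. Hence finitely many of their values define an injective map on $V$. The correlation functions at fixed points are uniform limits of Lipschitz functions of the background. So, for small $\delta_0$, every background is \emph{non-degenerate}: the same finitely many values $\la a(0)b(y)\ra$ define a map with a bounded $A$-linear left inverse.

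\subsection{Reflection positivity}

\begin{prop}\label{prop:RP}
Consider a background over $\C$ with $\Theta g=g$ and $\Theta\iota(a,0)=\iota(\Theta a,0)$. Let $o$ be a linear combination of products of fields at points of $\Z[i]$ with positive imaginary part, and let $o'$ be the translate of $\Theta o$ by $i$. Then $\la o'\cdot o\ra\geq0$.
\end{prop}

\begin{proof}
Let $\K$ be the space of translation invariant activities $K'$, with the norm of the uniform marking $K'^\flat(P)=K'(P)/|P|$. For an even $v\in F_{\leq2}$ put $K_v(P)=\prod_{B\subset P}v[B]$. Expanding in connected components gives
\[
\mathcal Z(K_v)=\Bigl\la\prod_B(1+v[B])\Bigr\ra_\T .
\]
We first find $v$ such that $K_v$ is driven to $K$ by the map $K'\mapsto\RG(g+(K'-K)^\flat)$, which fixes $K$.

Near $K$, this map is a small Lipschitz perturbation of the linear map $K'\mapsto\RG_1(K'^\flat)$. The latter preserves the subspace $\K_s$ of activities on small polymers, and it has norm at most $L^2\Gamma^{-8}$ on $\K/\K_s$. Put $p(K')=\pi(K'^\flat)$ on $\K_s$. The terms $a[B]$ live on single blocks, and the terms $o^{x_B}-a$ have no component in $V$ at any point. So, by Lemma \ref{lem:RG}(iii), $p$ intertwines the linear map with $\sum_dL^{-D_0}e^{d\cdot\partial}$, and the linear map has norm at most $L^{2-\Lambda}$ on $\ker p$. The operator $\sum_dL^{-D_0}e^{d\cdot\partial}$ is triangular with eigenvalues $L^{2-\Delta}$. For large $L$ and $\Gamma$, the circle of radius $\frac34$ therefore separates the spectrum, and the activities $v[B]$ form a complement to the inner spectral subspace. By the stable manifold theorem for such a splitting \cite[Theorem 5.1]{HPS}, the points converging to $K$ at rate $(\frac34)^m$ form a graph of small Lipschitz constant over the inner subspace. By the contraction principle it meets the family $K_v$ in a unique small $v$. Uniqueness gives $\Theta v=v$.

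Next we replace the factor $1+v[B_0]$ by $a[B_0]$, with $a\in V$. The corresponding insertions form a subspace of $E$ which is a graph of bounded slope over $\iota^0(V,0)$. Along the trajectory of $K_v$, insertions at the origin evolve by maps which are close to $S^0_0$ and converge to $S_0$. By Lemma \ref{lem:RG}(iii), these maps contract the set of such graphs, and their inverses on the graphs grow by at most $L^\Lambda$ per step. So the graphs converge to the invariant one, which is $\iota(V,0)$. Given $a$, let $a^{(k)}\in V$ be the vector whose insertion has $\Pi_0$-image $a$ after $k$ steps. When $l$ steps remain, this insertion is $O(L^{l\Lambda})$ uniformly in $k$, and it tends to $\iota(L^{lD}a,0)$ as $k\to\infty$. Also $(\Theta a)^{(k)}=\Theta a^{(k)}$.

On $\T_{j+k}$, take the product of all $1+v[B]$, and represent each field $a(x)$ of $o'\cdot o$ by replacing the factor at $L^kx$ with $a^{(k)}$. The reflection $z\mapsto\bar z+iL^k$ fixes two circles, and they contain no block centre because $L$ is odd. By (F3), the expectation is non-negative. Apply $k$ steps. Merged terms created at the early steps are negligible, and the long parts stay bounded as in Lemma \ref{lem:torus}. So we obtain bounded completions on $\T_j$ of the multiple insertions defining $\la o'\cdot o\ra$, up to errors that vanish as $k\to\infty$. Letting $k\to\infty$ and then $j\to\infty$ gives $c_0\la o'\cdot o\ra\geq0$. Finally, $c_0$ is real and close to $1$.
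\end{proof}

\subsection{A determinant bound}

The next estimate will be used to show that the spectrum is discrete. What matters is that it requires only polynomial smallness of $g$.

\begin{prop}\label{prop:det}
There is $c>0$ and, for every large integer $R$, a number $n_R$ with the following property. Let $\ba_1,\dots,\ba_m$ be products of fields, and let $\bb_1,\dots,\bb_m$ be linear combinations of products of fields at non-zero points. For all backgrounds over $\C$ with $\|g\|\leq R^{-2}$ and all large $k$,
\[
\bigl|\det\la(L^{-k}\cdot\ba_j)\,\bb_i\ra\bigr|\leq C\,n_R^k\,e^{-cRmk},
\]
where $C$ does not depend on $k$ or on the background.
\end{prop}

\begin{proof}
After a shift of $k$, the points of $\ba_j$ lie in $B_0$. Let $u_j\in E$ be its totally merged insertion. Up to negligible terms, the entries of the matrix are $\la u_j;\bb_i\ra_{k,0}$.

For $o\in\Ob(P)$ with $P\supset B_0$, let $\|o\|'$ be the supremum of $\|r^{-D_0}(oo')^0\|$ over all $r$ with $P^+\subset\Disc(0,r)$ and all observables $o'$ in $\Disc(0,r)\setminus P^+$ of norm at most $1$. Then $\|o\|'\leq\|o\|$. Moreover, $\|oo'\|'\leq\|o\|'\|o'\|$, and \eqref{eq:state} holds at $x=0$ with $\|o\|'$. Only these properties enter the planar estimates for an insertion at the origin. So those estimates remain true if this insertion, and the terms merged with it, are measured with the new seminorm.

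Let $Q$ and $Q'$ be the squares centred at $0$ with sides $2R+1$ and $2\lfloor R/4\rfloor+1$. On $E$ we use the seminorm $\|u\|'=\sum_P\Gamma^{|P\setminus Q'|}\|u(P)\|'$. Define
\[
\hat u(W)=\sum u(P)K(P_1)\cdots K(P_l),\qquad\tilde Su=S_0\hat u,
\]
where the sum is over disjoint $P,P_1,\dots,P_l$ such that each $P_i$ meets $Q$ and $Q\cup P\cup\bigcup P_i=W$. Passing from $u$ to $\hat u$ only regroups the sum over polymers, except for the negligible terms in which a polymer of $L^k\cdot\bb_i$ meets $Q$. By Lemma \ref{lem:torus}, $\la u;\bb_i\ra_{k,0}-\la\tilde Su;\bb_i\ra_{k-1,0}$ is a functional $\nu_{i,k}(u)$ of negligible norm. With $\nu_{i,0}=\la\,\cdot\,;\bb_i\ra_{0,0}$ we get
\begin{equation}\label{eq:conv}
\la u;\bb_i\ra_{k,0}=\sum_{l=0}^k\nu_{i,l}(\tilde S^{k-l}u).
\end{equation}

We claim that $\tilde S$ maps the unit ball into a union of $n_R$ balls of radius $\theta=e^{-cR}$. A component of $W\setminus Q$ that reaches outside $LQ'$ is large. So \eqref{eq:large} gives $|\overline W\setminus Q'|\leq|W\setminus Q|/2$ after rescaling. By the tree bound, a term $o$ of $\hat u(W)$ contributes to $\|\tilde Su\|'$ at most
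\[
\Gamma^{|\overline W\setminus Q'|}e^{C\|g\||\overline W|}\|o\|'\leq C(2\Gamma)^{|W\setminus Q|/2}\|o\|' .
\]
The sum of $\prod\gamma(P_i)\|K(P_i)\|$ over families meeting $Q$ is at most $e^{CR^2\|g\|}\leq C$. Put $n=|P\setminus Q'|+\sum|P_i|$. It follows that the terms with $n\geq R/10$ define an operator of norm at most $C(2/\Gamma)^{R/20}$.

There are finitely many configurations with $n<R/10$. The neighbourhood of a block covers an interval of radii of length less than $3$, and $Q'^+\subset\Disc(0,R/2)$. So each such configuration leaves free an annulus $r<|z|<r+1$ with $R/2\leq r\leq R-1$. Write the term as $o_{\rm in}o_{\rm out}$ accordingly. The factor $u(P)$ belongs to $o_{\rm in}$, since $P$ is connected. By \eqref{eq:tame},
\[
\|o_{\rm in}o_{\rm out}\|'\leq\|(r+1)^{-D_0}o_{\rm in}^0\|\,\|o_{\rm out}\|,\qquad\|r^{-D_0}o_{\rm in}^0\|\leq C\|u\|' .
\]
The operator $(r/(r+1))^{D_0}$ is compact and independent of the background. This proves the claim.

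Iterating the claim, the unit ball splits into $n_R^k$ classes, on each of which $\tilde S^lu$ is known up to $\theta^l$ for all $l\leq k$. By \eqref{eq:conv}, its image in $\C^m$ under $u\mapsto(\la u;\bb_i\ra_{k,0})_i$ is covered by $n_R^k$ balls of radius $C\theta^k$. Restricting to combinations of the $u_j$ and comparing volumes gives $|\det|^2\leq Cn_R^k\theta^{2mk}$.
\end{proof}

\section{Marginal deformations}\label{sec:deform}

From now on $F$ is tame and of K3 type. We first say what it means for a background to be superconformal. Throughout, $\bb$ denotes an arbitrary product of fields from $V$, and every statement on left currents comes with its mirror image for right currents.

\begin{itemize}
\item[(C1)] The correlation functions are continuous and translation invariant. They do not change if $\Omega$ is inserted, or if every $a(x)$ is replaced by $(\lambda^De^{i\vartheta s}a)(\lambda e^{i\vartheta}x)$, where $\lambda>0$ and $\vartheta\in\R$. Moreover, $\la\Omega(x)\ra=1$.
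\item[(C2)] For every left current $X$ we have $DX=h_XX$. The function $w\mapsto\la X(w)\bb\ra$ is holomorphic away from the points of $\bb$, and it is $O(w^{-2h_X})$ at infinity.
\end{itemize}

Write $\mu(a,x;b,z)$ for the merged insertion $\iota_{\{1,2\}}$ of the fields $a(x)$ and $b(z)$. It is placed at the block of $x$.

\begin{lem}\label{lem:OPE}
Assume \textup{(C1)}. For $0<|z|<1$, the vector $Y(b,z)a:=\Pi_x\mu(a,x;b,x+z)$ does not depend on $x$. It extends to all $z\neq0$ in such a way that
\[
Y(Ub,\lambda e^{i\vartheta}z)\,U=U\,Y(b,z),\qquad U=\lambda^De^{i\vartheta s},
\]
and it is uniformly bounded for $|z|=1$. As $z\to0$, locally uniformly in the other points,
\begin{equation}\label{eq:OPE}
\la b(x+z)a(x)\bb\ra=\la(Y(b,z)a)(x)\,\bb\ra+O\bigl(|z|^{\Lambda-\Delta_a-\Delta_b-2\delta}\bigr),
\end{equation}
and $\mu(a,x;b,x+z)-\iota(Y(b,z)a,x)$ obeys the same bound, uniformly in $x$. If \textup{(C2)} also holds, then $Y(X,z)$ is a Laurent polynomial in $z$ for every left current $X$.
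\end{lem}

\begin{proof}
For $|z|<1$ the two marks meet. So only the merged insertion contributes to correlation functions, and it evolves by the maps $S_x$. Choose $k$ with $L^{-1}\leq L^k|z|<1$. By \eqref{eq:merged}, the merged insertion $k$ steps earlier has norm $O(L^{k(\Delta_a+\Delta_b+2\delta)})$. Both estimates now follow from Lemma \ref{lem:Pi} and \eqref{eq:star}.

Next apply \eqref{eq:star} to $u=\mu(a,x;b,x+z)$ at the point $x/L^k$, and translate this point to $0$. For every $b'\in V$ and $y\neq0$ we get
\[
\bigl\la\bigl(L^{-k}\cdot b(z)a(0)\bigr)\,b'(y)\bigr\ra=\la(L^{-kD}\Pi_xu)(0)\,b'(y)\ra+O(L^{-k\Lambda}).
\]
By non-degeneracy and $\|L^{kD}\|\leq L^{k(\Lambda-4\delta)}$, the left-hand side determines $\Pi_xu$ up to $O(L^{-4k\delta})$. So $\Pi_xu$ inherits from the correlation functions the independence of $x$, the covariance and, for $b=X$, the holomorphy in $z$. Rotation covariance leaves only finitely many Laurent coefficients.
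\end{proof}

For $k\geq0$, we define the \emph{mode} $X_{(k)}\in\operatorname{End}V$ of the background as the coefficient of $z^{-k-1}$ in $Y(X,z)$. The symbols $L_n$ and $G_r$ now refer to these modes. If $\Delta_a<\Lambda-1$, the remainder in \eqref{eq:OPE} is $o(|z|^{-1})$. So the polar part of $\la X(w)a(x)\bb\ra$ at $x$ is
\begin{equation}\label{eq:polar}
\sum_{k\geq0}(w-x)^{-k-1}\la(X_{(k)}a)(x)\,\bb\ra .
\end{equation}
The last condition is the following.

\begin{itemize}
\item[(C3)] For $\Delta_a<\Lambda-1$, the function $\la a(x)\bb\ra$ is $C^1$ in $x$, with $\partial_x\la a(x)\bb\ra=\la(L_{-1}a)(x)\bb\ra$, and $L_0a=\half(D+s)a$. The vectors $J_{(0)}a$, for currents $J$ of weight one, and $X_{(k)}X'$, for all left and right currents $X,X'$, are the same as in $F$.
\end{itemize}

A background is \emph{superconformal} if it satisfies (C1)--(C3). Applying \eqref{eq:polar} twice to $\la X(w)X'(w')a(0)\bb\ra$, the usual contour argument and non-degeneracy show that its modes satisfy the commutation relations of two copies of $\W$, as long as the intermediate weights stay below $\Lambda-1$. In particular Lemma \ref{lem:BPS} applies to them. We can now state the main result.

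\begin{theo}\label{theo:main}
Let $F$ be a tame theory of K3 type, let $\varphi_1,\dots,\varphi_q$ be a basis of $\Marg$, and let $V=F_{<\Lambda}$, with $\Lambda$ as in Section \ref{sec:RG} and arbitrarily large. There is $\rho>0$ such that, for $t\in\C^q$ with $|t_j|<\rho$, there exist an operator $D=D_t$ on $V$ and correlation functions $\la a_1(x_1)\cdots a_n(x_n)\ra_t$, for all $n$, all $a_i\in V$ and all distinct $x_i\in\C$, with the following properties.
\begin{itemize}
\item[(i)] They are holomorphic in $t$, and for $t=0$ they are those of $F$.
\item[(ii)] They are graded symmetric and satisfy the bound \eqref{eq:growth}, the operator product expansion \eqref{eq:OPE} and the $N=(4,4)$ Ward identities \textup{(C1)--(C3)}.
\item[(iii)] They are the sums of the conformal perturbation series. That is, there are a field $\varphi=\sum t_j\varphi_j+O(|t|^2)$ with $D_t\varphi=2\varphi$ and counterterms $M_\eps\in\operatorname{End}V$ such that $\sum_jt_j\partial_{t_j}\la a_1(x_1)\cdots a_n(x_n)\ra_t$ is the limit as $\eps\to0$ of
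\begin{equation}\label{eq:bracket}
\begin{split}
[a_1(x_1)\cdots a_n(x_n)]_\eps:={}&\int_{\min_i|z-x_i|>\eps}\la a_1(x_1)\cdots a_n(x_n)\varphi(z)\ra_t\,\dd^2z\\
&+\sum_i\la a_1(x_1)\cdots(M_\eps a_i)(x_i)\cdots a_n(x_n)\ra_t .
\end{split}
\end{equation}
\item[(iv)] For real $t$ they are reflection positive.
\item[(v)] For real $t$, the generator of dilations on the Hilbert space generated by the fields of $F_{<\Lambda-1}$ has discrete spectrum with finite multiplicities.
\end{itemize}
\end{theo}

\begin{rem}
Parts (ii) and (iv) contain the Euclidean covariance, symmetry, positivity and linear growth conditions of Osterwalder and Schrader \cite{OS}. For real $t$ we therefore obtain Wightman fields on two-dimensional Minkowski space. Note also that (v) concerns the whole spectrum, and not only its part below $\Lambda$.
\end{rem}

The proof occupies Sections \ref{sub:flow}--\ref{sub:end}. We construct superconformal backgrounds $y_n$ over $A_n$ by induction, starting from $y_1=y^0$, with a parameter $\rho$ that does not depend on $n$.

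\subsection{The flow of backgrounds}\label{sub:flow}

A dot denotes the derivation $\sum t_j\partial_{t_j}$ of $A_{n+1}$. It takes values in the $A_n$-module $\m/\m^{n+1}$, and there it has an inverse of norm at most $1$. In the Leibniz rule, the factors without a dot are needed only modulo $\m^n$.

Suppose that $y_n=(g,\iota,D)$ is superconformal and $\Theta$-invariant. Here $\Theta$ fixes the $t_j$, and for $\iota$ we disregard the null set of points lying on the boundary of a block at some scale. Express each $\varphi_j$ once and for all as a sum of vectors $G_{-\half}\bar G_{-\half}\chi$. Evaluate this expression with the modes of $y_n$, take the $\Theta$-fixed part, and call it $\varphi_j(y_n)$. Put $\varphi=\sum t_j\varphi_j(y_n)$. Then $\|\varphi\|\leq C\rho$, and $\varphi$ has the properties listed in Lemma \ref{lem:BPS}. In particular $D\varphi=2\varphi$.

Decompose the operators on $V$ into blocks according to the weights. There are a unique block diagonal $\dot D$ and a unique $M$ without diagonal blocks such that
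\[
\Phi:=\int_0^{2\pi}Y(\varphi,e^{i\vartheta})\,\dd\vartheta=[D,M]-\dot D .
\]
Both commute with $s$ and have norm at most $C\|\varphi\|$, because the weights are $5\delta$ apart. Also $\dot D\Omega=0$, because $\la\varphi(z)\ra=0$ by scale invariance. Let $(\lambda^D)^\cdot$ be the derivative of $\lambda^D$ in the direction $\dot D$, and put
\[
M_\eps=\eps^DM\eps^{-D}+\eps^D(\eps^{-D})^\cdot .
\]
A direct computation gives
\begin{equation}\label{eq:M}
\eps\partial_\eps M_\eps=\eps^D\Phi\,\eps^{-D},\qquad M_{\lambda\eps}\lambda^D+(\lambda^D)^\cdot=\lambda^DM_\eps .
\end{equation}
We define
\begin{equation}\label{eq:flow}
\begin{gathered}
\dot g=\int_{B_0}\iota(\varphi,z)\,\dd^2z,\\
\dot\iota(a,x)=\lim_{\eps\to0}\Bigl(\int_{|z-x|>\eps}\mu(a,x;\varphi,z)\,\dd^2z+\iota(M_\eps a,x)\Bigr).
\end{gathered}
\end{equation}
The last integral converges at infinity by \eqref{eq:merged}. The limit exists by the first identity in \eqref{eq:M} and Lemma \ref{lem:OPE}, whose remainder is $O(|z-x|^{-2+3\delta})$. Thus $\dot y=(\dot g,\dot\iota,\dot D)$ satisfies
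\begin{equation}\label{eq:apriori}
\|\dot y\|\leq C\rho,
\end{equation}
with $C$ independent of $n$. We fix $\rho=\delta_0/C$. Let $y_{n+1}$ be the triple over $A_{n+1}$ with constant term $y^0$ and derivative $\dot y$. It lies within $\delta_0$ of $y^0$, and it is $\Theta$-invariant. It reduces to $y_n$ modulo $\m^n$, by induction, because all our formulas commute with reduction.

\begin{lem}
The triple $y_{n+1}$ is a background.
\end{lem}

\begin{proof}
It suffices to check the derivatives of the two equations. By \eqref{eq:refine} and $D\varphi=2\varphi$,
\begin{equation}\label{eq:eigen}
\sum_dS_d\,\dot g=\int_{LB_0}L^{-2}\iota(\varphi,z/L)\,\dd^2z=\dot g .
\end{equation}
By \eqref{eq:dR}, the derivative of $\RG(g)-\Sigma g$ vanishes.

Let $m(z)$ be the merged term created in one step from $\iota(a,x)$ and $\iota(\varphi,z)$. It vanishes for $|z-x|<1$, and
\[
\int m(z)\,\dd^2z=\dot S_x\,\iota(a,x),\qquad L^{-2}\mu(L^{-D}a,x/L;\varphi,z/L)=S_x\,\mu(a,x;\varphi,z)+m(z).
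\]
Integrate the second equation over $|z-x|>\eps$, and use \eqref{eq:M} with $\lambda=L^{-1}$. In the limit we obtain
\[
\dot\iota(L^{-D}a,x/L)+\iota((L^{-D})^\cdot a,x/L)=S_x\,\dot\iota(a,x)+\dot S_x\,\iota(a,x),
\]
which is the derivative of \eqref{eq:refine}.
\end{proof}

\begin{lem}\label{lem:var}
The correlation functions of $y_{n+1}$ satisfy $\la\bb\ra^\cdot=\lim_{\eps\to0}[\bb]_\eps$, locally uniformly in the points. They also satisfy \textup{(C1)}.
\end{lem}

\begin{proof}
We first show that, for a multiple insertion $\bu$ independent of $t$,
\begin{equation}\label{eq:omegadot}
\omega(\bu)^\cdot=\int\omega\bigl(\bu,\iota(\varphi,z)\bigr)\,\dd^2z .
\end{equation}
The integrand is $O(|z|^{-2-\delta})$. This follows by merging $\bu$ and applying \eqref{eq:star} with $L^k$ comparable to $|z|$, since $\la\Omega(0)\varphi(z)\ra=0$. Let $\nu(\bu)$ be the difference of the two sides. Under one step, each side turns into the same expression for the new multiple insertion, plus the terms in which $\dot g$ has merged with $\bu$. For the right-hand side this uses \eqref{eq:eigen}. The merged terms agree, so $\nu$ is invariant under a step. It remains to consider single insertions at $B_0$. There $\nu$ is bounded and $\nu S_0=\nu$, so $\nu=\nu(\iota(\Omega,0))\,\omega$ by \eqref{eq:top}. Differentiating $\omega(\iota(\Omega,0))=1$ and using \eqref{eq:flow} gives $\nu(\iota(\Omega,0))=-\lim[\Omega(0)]_\eps$. This is zero, because one-point functions of positive weight vanish. So \eqref{eq:omegadot} holds.

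Now let $\eps=L^{-k}$, $a_i'=L^{kD}a_i$ and $x_i'=L^kx_i$. Up to negligible terms, $\la a_1(x_1)\cdots a_n(x_n)\ra$ is the value of $\omega$ on the insertions $\iota(a_i',x_i')$, and the same holds for its derivative. Differentiate by \eqref{eq:omegadot} and \eqref{eq:flow}. In \eqref{eq:omegadot} the points with $|z-x_i'|<1$ contribute zero. Add to this integral the parts $|z-x_i'|>1$ of the integrals in \eqref{eq:flow}. The sum is the integral in \eqref{eq:bracket}, except for terms in which two of the $x_i'$ are merged, or $\varphi$ lies near one of them and is merged with another. By \eqref{eq:merged} and the decay in $z$ noted above, these terms are negligible after integration.

What remains at $x_i'$ is an insertion of norm $O(L^{k(\Lambda-3\delta)})$. By \eqref{eq:M}, its image under $\Pi_{x_i'}$ is $ML^{kD}a_i+(L^{kD})^\cdot a_i$. By \eqref{eq:star}, it contributes the field $(M_\eps a_i)(x_i)$, with an error that tends to zero. This proves the formula along $\eps=L^{-k}$. The full limit exists locally uniformly by \eqref{eq:OPE} and \eqref{eq:M}.

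The formula shows continuity and covariance under translations and rotations. Covariance under dilations follows from the second identity in \eqref{eq:M}. The statements about $\Omega$ follow from $M_\eps\Omega\to0$.
\end{proof}

\subsection{The Ward identities}\label{sub:Ward}

The following proposition completes the induction.

\begin{prop}
The background $y_{n+1}$ satisfies \textup{(C2)} and \textup{(C3)}.
\end{prop}

\begin{proof}
The blocks of $M_\eps$ that raise the weight tend to zero, and we omit them. Let $X$ be a left current, $h=h_X$ and $\psi=X_{(1)}\varphi$. By \eqref{eq:polar} and \eqref{eq:total}, the polar part of $\la X(w)\varphi(z)\bb\ra$ at $w=z$ is the total derivative
\begin{equation}\label{eq:derivative}
\partial_z\Bigl(\frac{\la\psi(z)\bb\ra}{w-z}\Bigr).
\end{equation}
By the maximum principle, the regular part stays bounded as $z\to w$. By (C3) for $y_n$, correlation functions are $C^2$ in the position of any field of weight at most $3$. So the average of $\la X(w)\varphi(z)\bb\ra$ over $|z-w|=\eps$ is bounded as $\eps\to0$. By \eqref{eq:OPE} and non-degeneracy, $\eps^D\Phi\,\eps^{-D}X=O(\eps^2)$. Hence $\Phi X$ has only components of weight greater than $h$. It follows that $\dot DX=0$ and that $X$ needs no counterterm.

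\smallskip\noindent
\emph{Holomorphy and modes.} Let $\Delta_a<\Lambda-1$, and let $U$ be a disc around $x$ whose closure avoids the points of $\bb$. Choose a smooth compactly supported function $\beta$, equal to $1$ near $\overline U$ and to $0$ near those points. The function
\[
\la X(w)a(x)\varphi(z)\bb\ra-\sum_k\frac{\la(X_{(k)}a)(x)\varphi(z)\bb\ra}{(w-x)^{k+1}}-\partial_z\Bigl(\beta(z)\frac{\la\psi(z)a(x)\bb\ra}{w-z}\Bigr)
\]
is holomorphic in $w\in U$. Integrate it over the region used in $[X(w)a(x)\bb]_\eps$. The hole at $w$ changes the integrals of this function and of the middle term by $O(\eps^2)$ only. By Stokes' theorem, the total derivative gives boundary terms at $w$ and at $x$. The one at $w$ is an angular integral of $e^{-2i\vartheta}$ times a continuous function, so it tends to zero. The one at $x$ is
\[
-\frac12\int_0^{2\pi}\frac{\bar\zeta\,\la\psi(x+\zeta)a(x)\bb\ra}{w-x-\zeta}\,\dd\vartheta,\qquad\zeta=\eps e^{i\vartheta}.
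\]
We expand it in powers of $\zeta/(w-x)$ and use \eqref{eq:OPE}, whose remainder is $o(\eps^{-1})$. Put
\[
Z_{k,\eps}=-\frac12\int_0^{2\pi}\zeta^k\bar\zeta\,Y(\psi,\zeta)\,\dd\vartheta,\qquad Z'_{k,\eps}=Z_{k,\eps}+[X_{(k)},M_\eps].
\]
Only finitely many of these operators are non-zero. Including the counterterms, we find that
\[
[X(w)a(x)\bb]_\eps=H_\eps(w)+\sum_k\frac{[(X_{(k)}a)(x)\bb]_\eps+\la(Z'_{k,\eps}a)(x)\bb\ra}{(w-x)^{k+1}}+o(1)
\]
locally uniformly on $U\setminus\{x\}$, with $H_\eps$ holomorphic on $U$. By Lemma \ref{lem:var}, $\la X(w)a(x)\bb\ra^\cdot$ is holomorphic on $U\setminus\{x\}$. Taking $a=\Omega$ gives the holomorphy in (C2). So the modes of $y_{n+1}$ are defined and \eqref{eq:polar} holds for them. Comparing polar parts and using non-degeneracy, we get
\begin{equation}\label{eq:modedot}
\dot X_{(k)}a=\lim_{\eps\to0}Z'_{k,\eps}a .
\end{equation}
The left-hand side has weight $\Delta_a+h-k-1$. Since $D-D_0$ is nilpotent, the components of this weight of $Z_{k,\eps}a$ and $Z'_{k,\eps}a$ are polynomials in $\log\eps$. They agree at $\eps=1$, because $M$ has no diagonal blocks. A convergent polynomial is constant. Therefore
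\begin{equation}\label{eq:resonant}
\dot X_{(k)}a=\text{the component of weight $\Delta_a+h-k-1$ of }Z_{k,1}a,
\end{equation}
and this vanishes if $Z_{k,\eps}a\to0$.

\smallskip\noindent
\emph{Proof of \textup{(C3)}.} If $h=1$, then $\psi=0$ and so $\dot X_{(k)}=0$. If $X=T$, then $\psi=\varphi$ and $Z_{1,1}=-\Phi/2$, so $\dot L_0=\dot D/2$. When we differentiate $[a(x)\bb]_\eps$ in $x$, the moving boundary produces the term $Z_{0,\eps}$ of $T$. Thus
\[
\partial_x[a(x)\bb]_\eps=[(L_{-1}a)(x)\bb]_\eps+\la(Z'_{0,\eps}a)(x)\bb\ra+o(1)
\]
locally uniformly. With \eqref{eq:modedot} and its mirror image, this gives the statement on derivatives.

It remains to show that $Z_{k,\eps}X'\to0$ for every current $X'$. Apply \eqref{eq:polar} for $X'$ to $\la\psi(\zeta)X'(0)\bb\ra$. If $X'$ is a left current, this function is $\zeta^{-2}f_2(\zeta)+\zeta^{-1}f_1(\zeta)+O(1)$, with $f_1,f_2$ of class $C^2$. By Taylor's formula, its angular integral against $\zeta^k\bar\zeta$ tends to zero. If $X'$ is a right current, Lemma \ref{lem:BPS} shows that the function is $\bar\zeta^{-2}f(\zeta)-\bar\zeta^{-1}\bar\partial f(\zeta)+O(1)$, with $f$ of class $C^2$. For $k\geq1$ both terms give zero in the limit. For $k=0$ they give $2\pi\bar\partial f(0)$ and its opposite. The claim follows from \eqref{eq:OPE} and non-degeneracy.

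\smallskip\noindent
\emph{Decay at infinity.} We first show that $\la\psi(z)a(0)\ra=0$ for $\Delta_a<h$, by induction on $\Delta_a$. Apply the residue theorem to $w^2\la T(w)\psi(z)a(0)\ra$ and to its mirror image. The vector $\psi$ is quasi-primary, and the terms with $L_1a$ and $\bar L_1a$ vanish by induction. So the two-point function is homogeneous of degree $-2h$. By (C1), $\la\psi(z)\,((D-h)a)(0)\ra=0$, and $D-h$ is invertible in this weight. This proves the assertion. By scaling and \eqref{eq:star}, it follows that $\la\psi(z)\bb\ra=O(|z|^{-2h+\delta})$ for every $\bb$.

Now let $\beta$ vanish near the points of $\bb$ and be equal to $1$ for $|z|\geq R-1$. The function
\[
\la X(w)\varphi(z)\bb\ra-\partial_z\Bigl(\beta(z)\Bigl(\frac zw\Bigr)^{2h-1}\frac{\la\psi(z)\bb\ra}{w-z}\Bigr)
\]
is holomorphic for $|w|>R$ and vanishes to order $2h$ at $w=\infty$. So do the counterterms in $[X(w)\bb]_\eps$. The boundary terms of the total derivative tend to zero, at $w$ as before, and at infinity by the bound just proved. Hence $\la X(w)\bb\ra^\cdot$ is a locally uniform limit of holomorphic functions on $|w|>R$ vanishing to order $2h$ at infinity, and it has the same property.
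\end{proof}

\subsection{End of the proof}\label{sub:end}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By \eqref{eq:apriori}, the $y_n$ are the truncations of a background over $A_\infty$. Evaluating it at $t$ gives backgrounds $y(t)$ over $\C$. Their correlation functions are power series in $t$, which converge locally uniformly in the polydisc and in the points. Conditions (C1)--(C3) hold for each coefficient, so they hold for the sum. The limit of \eqref{eq:bracket} exists in $A_\infty$ by Lemma \ref{lem:OPE}, and Lemma \ref{lem:var} identifies its coefficients. Together with Proposition \ref{prop:corr}, this proves (i)--(iii).

For real $t$, Proposition \ref{prop:RP} applies to $y(t)$. By translation and dilation covariance, reflection positivity in the real axis holds for points of $L^{-k}(\Z[i]-i/2)$, for every $k$. By continuity it holds for all points of the upper half-plane. This is (iv).

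We turn to (v). Apply the residue theorem to $T$ and $\bar T$ multiplied by quadratic polynomials. By (C2) and (C3), the correlation functions of fields in $F_{<\Lambda-1}$ are invariant under the Lie algebra of $\mathrm{SL}(2,\C)$, hence M\"obius covariant. The Cayley transform then turns (iv) into reflection positivity in the unit circle. Let $\mathcal H_t$ be the resulting Hilbert space, in which the vectors created by products of fields in the unit disc span a dense subspace. Dilations by $\lambda\leq1$ act on these vectors as a symmetric semigroup. Its matrix elements are continuous, and they are bounded by \eqref{eq:star}. By the iterated Schwarz inequality it extends to a contraction semigroup $\lambda^{\mathbf D}$, with $\mathbf D\geq0$ self-adjoint.

Fix a real $t\neq0$, and suppose that the spectral subspace of $\mathbf D$ for some interval $[0,E_0]$ has infinite dimension. For every $m$ there are products $\ba_1,\dots,\ba_m$ whose vectors have linearly independent projections on this subspace. Let $\bb_i$ be their reflections in the circle, for this value of $t$, and put
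\[
d_k(\zeta)=\det\la(L^{-k}\cdot\ba_j)\,\bb_i\ra_{\zeta t}.
\]
Then $d_k(1)$ is a Gram determinant for $L^{-k\mathbf D}$, so $|d_k(1)|\geq c_mL^{-kE_0m}$ with $c_m>0$. Choose $\zeta_1>1$ such that $\zeta_1t$ lies in the polydisc. The $d_k$ are holomorphic, and by \eqref{eq:star} they are bounded on $|\zeta|\leq\zeta_1$ uniformly in $k$. Since $\|g(\zeta t)\|\leq C|\zeta|$, Proposition \ref{prop:det} applies on the circle $|\zeta|=C^{-1}R^{-2}$. The three circles theorem and the limit $k\to\infty$ give
\[
E_0\,m\log L\geq\frac{\log\zeta_1}{\log(C\zeta_1R^2)}\,\bigl(cRm-\log n_R\bigr).
\]
Divide by $m$ and let $m\to\infty$. We obtain $E_0\geq c'R/\log R$ for all large $R$, which is absurd.
\end{proof}

\subsection{The K3 family}

\begin{theo}\label{theo:K3}
The theory $F_\Xi$ of Example \ref{ex:GTVW} belongs to a real analytic family of unitary $N=(4,4)$ theories with central charge $6$ and discrete spectrum, in the sense of Theorem \ref{theo:main}, parametrized by a neighbourhood of $0$ in $\Marg\cong\R^{80}$. For almost every $t$ the following hold.
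\begin{itemize}
\item[(i)] Among the $18$ holomorphic fields of weight one of $F_\Xi$, only the three currents of $\W$ remain holomorphic, and similarly on the right.
\item[(ii)] The generator of dilations has an irrational eigenvalue. In particular the theory is not rational.
\end{itemize}
\end{theo}

\begin{proof}
The family exists by Proposition \ref{prop:tame} and Theorem \ref{theo:main}. Write $F=F_\Xi$, and let $J=J^{(1)}+\dots+J^{(6)}\in F_{1,0}=\mathfrak{sl}_2^{\oplus6}$. In $F$, the singular part of $Y(\varphi,z)J$ is $-z^{-1}J_{(0)}\varphi$, up to terms with positive powers of $\bar z$. So the mirror image of \eqref{eq:resonant} gives
\[
\bar L_{-1}J=\pi J_{(0)}\varphi+O(|t|^2),\qquad\varphi=\sum t_j\varphi_j,
\]
where $J_{(0)}$ is the undeformed mode. By analyticity, (i) follows if we find $\varphi\in\Marg\otimes\C$ whose annihilator in $F_{1,0}$ is the first $\mathfrak{sl}_2$.

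We have $\Marg\otimes\C=\bigoplus_{j=2}^6U_j\otimes\bar U_j$, with summands in different sectors. Here $U_j$ is spanned by the vectors $G_{-\half}\chi$, where $\chi$ runs over the lowest weight space $\C^2\otimes\C^2$ of the left module with spin $\half$ in positions $1$ and $j$. Choose $\varphi$ with all components of full rank, and suppose $J_{(0)}\varphi=0$. Then $J_{(0)}U_j=0$ for all $j$. The space $U_j$ has spin $0$ in positions $1$ and $j$. So $J'=J-J^{(1)}-J^{(j)}$ kills both $U_j$ and $\chi$, and $(J'_{(0)}G)_{-\half}\chi=0$. By equivariance, the map $(G',\chi)\mapsto G'_{-\half}\chi$, for $G'\in(\C^2)^{\otimes6}$, is a non-zero multiple of the contraction in positions $1$ and $j$. Hence $J'_{(0)}G=0$. Also $J'_{(1)}G\in F_{\half,0}=0$. Thus $J'$ commutes with the odd currents, and so with $T$. This forces $J'=J'_{(1)}T=0$. Using two values of $j$, we get $J=J^{(1)}$.

For (ii), let $t$ be real. By non-degeneracy, $J\mapsto J(0)$ embeds $F_{1,0}$ in $\mathcal H_t$, and $\mathbf D$ acts on the image as $D_t$. So $D_t$ is diagonalizable on $F_{1,0}$. Suppose that it is the identity there. By (C1), the two-point functions of these fields are multiples of $(x-y)^{-2}$. Then $\bar L_{-1}J$ has zero norm in the half-plane. By the Schwarz inequality and non-degeneracy, $\bar L_{-1}J=0$ for all $J\in F_{1,0}$. By (i), this is false for almost every $t$. Hence some coefficient of the characteristic polynomial of $D_t$ on $F_{1,0}$ is a non-constant analytic function of $t$. It is irrational outside a null set, and then so is one of the eigenvalues.
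\end{proof}

\begin{thebibliography}{BGKRX26}

\bibitem[AMT24]{AMT} M.~S. Adamo, Y. Moriwaki and Y. Tanimoto, Osterwalder--Schrader axioms for unitary full vertex operator algebras, arXiv:2407.18222.

\bibitem[AM94]{AM} P.~S. Aspinwall and D.~R. Morrison, String theory on K3 surfaces, arXiv:hep-th/9404151.

\bibitem[BGKRX26]{BGKRX} G. Baverez, C. Guillarmou, A. Kupiainen, R. Rhodes and Y. Xie, Virasoro conformal blocks and modular functor from Liouville CFT, arXiv:2610.03540.

\bibitem[BFM07]{BFM} G. Benfatto, P. Falco and V. Mastropietro, Functional integral construction of the massive Thirring model: verification of axioms and massless limit, \emph{Comm. Math. Phys.} 273 (2007).

\bibitem[Bry09]{Bry} D.~C. Brydges, Lectures on the renormalisation group, in \emph{Statistical Mechanics}, IAS/Park City Math. Ser. 16, Amer. Math. Soc., 2009.

\bibitem[BY90]{BY} D.~C. Brydges and H.-T. Yau, Grad $\phi$ perturbations of massless Gaussian fields, \emph{Comm. Math. Phys.} 129 (1990).

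\bibitem[CG25]{CG} S. Carpi and T. Gaudio, Conformal nets from minimal $W$-algebras, arXiv preprint, 2025.

\bibitem[CKLW18]{CKLW} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} 254 (2018).

\bibitem[GTVW14]{GTVW} M.~R. Gaberdiel, A. Taormina, R. Volpato and K. Wendland, A K3 sigma model with $\Z_2^8:\mathbb M_{20}$ symmetry, \emph{J. High Energy Phys.} 02 (2014), 022.

\bibitem[GMR21]{GMR} A. Giuliani, V. Mastropietro and S. Rychkov, Gentle introduction to rigorous renormalization group: a worked fermionic example, \emph{J. High Energy Phys.} 01 (2021), 026.

\bibitem[GKRV24]{GKRV} C. Guillarmou, A. Kupiainen, R. Rhodes and V. Vargas, Conformal bootstrap in Liouville theory, \emph{Acta Math.} 233 (2024).

\bibitem[HM20]{HM} J.~A. Harvey and G.~W. Moore, Moonshine, superconformal symmetry, and quantum error correction, \emph{J. High Energy Phys.} 05 (2020), 146.

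\bibitem[HT25]{HT25} A.~G. Henriques and J.~E. Tener, Every conformal net has an associated unitary VOA, arXiv:2507.20735.

\bibitem[HT26]{HT26} A.~G. Henriques and J.~E. Tener, Integrable VOAs, arXiv:2612.14770.

\bibitem[HPS77]{HPS} M.~W. Hirsch, C.~C. Pugh and M. Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HH15]{HH} J. Holland and S. Hollands, Recursive construction of operator product expansion coefficients, \emph{Comm. Math. Phys.} 336 (2015).

\bibitem[HK07]{HK} Y.-Z. Huang and L. Kong, Full field algebras, \emph{Comm. Math. Phys.} 272 (2007).

\bibitem[KW04]{KW} V.~G. Kac and M. Wakimoto, Quantum reduction and representation theory of superconformal algebras, \emph{Adv. Math.} 185 (2004).

\bibitem[KS01]{KS} M. Kontsevich and Y. Soibelman, Homological mirror symmetry and torus fibrations, in \emph{Symplectic Geometry and Mirror Symmetry}, World Scientific, 2001.

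\bibitem[KP86]{KP} R. Koteck\'y and D. Preiss, Cluster expansion for abstract polymer models, \emph{Comm. Math. Phys.} 103 (1986).

\bibitem[MT03]{MT} G. Mason and M.~P. Tuite, Torus chiral $n$-point functions for free boson and lattice vertex operator algebras, \emph{Comm. Math. Phys.} 235 (2003).

\bibitem[Mor23]{Mor} Y. Moriwaki, Two-dimensional conformal field theory, full vertex algebra and current-current deformation, \emph{Adv. Math.} 427 (2023).

\bibitem[NW01]{NW} W. Nahm and K. Wendland, A hiker's guide to K3. Aspects of $N=(4,4)$ superconformal field theory with central charge $c=6$, \emph{Comm. Math. Phys.} 216 (2001).

\bibitem[Ons39]{Ons} L. Onsager, Electrostatic interaction of molecules, \emph{J. Phys. Chem.} 43 (1939).

\bibitem[OAI26]{OAI} OpenAI, Strongly rational unitary vertex operator algebras and conformal nets, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[OS75]{OS} K. Osterwalder and R. Schrader, Axioms for Euclidean Green's functions II, \emph{Comm. Math. Phys.} 42 (1975).

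\bibitem[RSZ94]{RSZ} K. Ranganathan, H. Sonoda and B. Zwiebach, Connections on the state-space over conformal field theories, \emph{Nuclear Phys. B} 414 (1994).

\bibitem[Sei88]{Sei} N. Seiberg, Observations on the moduli space of superconformal field theories, \emph{Nuclear Phys. B} 303 (1988).

\end{thebibliography}

\end{document}
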